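\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}

\title{Banach spaces of uncountable cofinality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\cof}{\operatorname{cof}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\begin{abstract}
The cofinality of an infinite-dimensional Banach space is the least length of an increasing chain of proper closed subspaces with dense union. It is countable exactly when the space has an infinite-dimensional separable quotient, and this is now known to fail consistently. We prove in ZFC that the cofinality is always at most $\omega_1$. In fact, a space with no separable quotient is the union of such a chain of every regular uncountable length up to its density. The main tool is an approximate, transfinite Josefson--Nissenzweig theorem for spaces not containing $\ell_1$.
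\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an infinite-dimensional Banach space, real or complex, and let $\lambda$ be an infinite cardinal. An \emph{exhausting chain} of length $\lambda$ in $X$ is a strictly increasing sequence $\{X_{\alpha}\}_{\alpha < \lambda}$ of closed subspaces whose union is dense. The least $\lambda$ for which there is such a chain is the \emph{cofinality} $\cof(X)$. This is a regular cardinal, no larger than the density $\dens(X)$. By a theorem of Saxon and Wilansky \cite{SW}, $\cof(X) = \omega$ if and only if $X$ has a \emph{separable quotient}, by which we always mean an infinite-dimensional one. For example, all infinite-dimensional dual spaces have cofinality $\omega$ \cite{ADK}. The separable quotient problem asks whether $\omega$ is the only possible value. A recent preprint of OpenAI \cite{OAI} (see also \cite{Arg}) shows that it is if the continuum $\mathfrak{c}$ is real-valued measurable, while under the continuum hypothesis there is a space of density $\omega_1$ with no separable quotient.

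This leaves the question of how large the cofinality can be, and in particular whether it can exceed $\omega_1$. The invariant, usually associated with Odell, is the linear counterpart of Koppelberg's cofinality of a Boolean algebra \cite{Kop}. Both are discussed by Geschke \cite{Ge}, and the Boolean form of the question is \cite[Question 0.1]{Ge}. For Banach spaces the best ZFC bound known to us is $\cof(X) \leq \mathfrak{c}$, which one gets by factoring out the common kernel of a linearly independent sequence of functionals. The bound $\omega_1$ has been available under extra hypotheses. An argument of G{\l}odkowski and Koszmider \cite[Section 4]{GK} yields it if all compact Hausdorff spaces with a small diagonal are metrizable, as happens under the proper forcing axiom \cite{DP}. We prove that no extra hypothesis is needed (Theorem \ref{main}).

The starting point is the theorem of Josefson \cite{Jo} and Nissenzweig \cite{Ni}, that the dual of an infinite-dimensional Banach space contains a weak$^*$ null sequence of unit vectors. We obtain an approximate version for sequences of uncountable length.

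\begin{bigtheorem}\label{approximate}
Let $X$ be a Banach space containing no isomorphic copy of $\ell_1$, let $\lambda$ be a regular uncountable cardinal, and let $0 < \varepsilon < 1$. Then $\lambda \leq \dens(X)$ if and only if there are norm one functionals $\{f_{\alpha}\}_{\alpha < \lambda}$ in $X^*$ such that
\[
\limsup_{\alpha < \lambda} |f_{\alpha}(x)| \leq \varepsilon \|x\| \qquad \text{for every } x \in X.
\]
\end{bigtheorem}

When $X$ has no separable quotient, the error $\varepsilon$ can be removed by using countably many of these sequences at once. This determines all the regular lengths of exhausting chains in such a space.

\begin{bigtheorem}\label{lengths}
For an infinite-dimensional Banach space $X$ with no separable quotient and an infinite regular cardinal $\lambda$, the conditions below are equivalent.

\begin{enumerate}

\item $X$ has an exhausting chain of length $\lambda$.

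\item There are norm one functionals $\{f_{\alpha}\}_{\alpha < \lambda}$ in $X^*$ such that for every $x \in X$ the set $\{\alpha < \lambda \mid f_{\alpha}(x) \neq 0\}$ is bounded in $\lambda$.

\item $\omega_1 \leq \lambda \leq \dens(X)$.

\end{enumerate}
\end{bigtheorem}

The case $\lambda = \omega_1$ settles the question.

\begin{bigtheorem}\label{main}
Every infinite-dimensional Banach space $X$ satisfies $\cof(X) \leq \omega_1$. More precisely, either $X$ has a separable quotient, or $X$ is the union of a strictly increasing $\omega_1$-sequence of closed subspaces.
\end{bigtheorem}

In view of the example in \cite{OAI}, this is the best bound that ZFC can prove. Theorem \ref{main} also turns the separable quotient problem into a choice between two values: every counterexample, in any model of set theory, has cofinality exactly $\omega_1$.

There are consequences for some other problems about nonseparable spaces. G{\l}odkowski and Koszmider ask whether every nonseparable Banach space is covered by $\omega_1$ closed hyperplanes, and they relate this to small diagonals and to overcomplete sets \cite{GK}. A compact space $K$ has a \emph{small diagonal} if each uncountable subset of $K^2$ disjoint from the diagonal has an uncountable subset whose closure is disjoint from the diagonal. A set $Y \subseteq X$ of cardinality $\dens(X)$ is \emph{overcomplete} if each subset of $Y$ of that same cardinality has dense linear span \cite{RS}.

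\begin{bigtheorem}\label{consequences}
An infinite-dimensional Banach space $X$ has a separable quotient in each of the following cases.

\begin{enumerate}

\item $X$ is not covered by $\omega_1$ closed hyperplanes.

\item The dual ball of $X$, in the weak$^*$ topology, has a small diagonal.

\item $\dens(X) \geq \omega_2$ and $X$ contains an overcomplete set.

\end{enumerate}
\end{bigtheorem}

Theorem \ref{approximate} is proved in Section \ref{secapproximate} and Theorem \ref{lengths} in Section \ref{seclengths}. Theorems \ref{main} and \ref{consequences} are deduced in Section \ref{secmain}. Beyond elementary functional analysis, the proofs use only Rosenthal's $\ell_1$ theorem and standard facts about summing operators.

\section{Proof of Theorem \ref{approximate}}\label{secapproximate}

Throughout this section $X$ is a Banach space and $\lambda$ is a regular uncountable cardinal.

\begin{notation}
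We write $B_X$ for the closed unit ball of $X$. If $\{a_{\xi}\}_{\xi < \lambda}$ is a bounded sequence of reals and $A \subseteq \lambda$ is unbounded, then
\[
\limsup_{\xi \in A} a_{\xi} = \inf_{\alpha < \lambda} \sup \{a_{\xi} \mid \xi \in A,\ \xi \geq \alpha\},
\]
and $\liminf_{\xi \in A} a_{\xi}$ is defined symmetrically. If $c$ is either of these two numbers and $\eta > 0$, then the set $\{\xi \in A \mid |a_{\xi} - c| < \eta\}$ is unbounded in $\lambda$.
\end{notation}

\begin{definition}
Suppose that a sequence $\{\varphi_{\xi}\}_{\xi < \lambda}$ in $B_{X^*}$ has been fixed. The \emph{oscillation} of $x \in X$ along an unbounded set $A \subseteq \lambda$ is
\[
\osc(x, A) = \limsup_{\xi \in A} \re \varphi_{\xi}(x) - \liminf_{\xi \in A} \re \varphi_{\xi}(x).
\]
Note that $\osc(tx, A) = |t| \osc(x, A)$ for real $t$.
\end{definition}

We use the following theorem of Rosenthal \cite{Ro}. The complex case is due to Dor \cite{Dor}.

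\begin{proposition}\label{Rosenthal}
If $X$ contains no isomorphic copy of $\ell_1$, then every bounded sequence in $X$ has a weakly Cauchy subsequence.
\end{proposition}

The first lemma finds finitely many unbounded sets along which every vector has small oscillation on average. It is a form of Bourgain's theorem on small convex combinations of weak$^*$ slices in duals of spaces not containing $\ell_1$ (see \cite{GGMS}). We give a direct proof. Tree arguments of this kind are familiar from proofs of the Josefson--Nissenzweig theorem \cite{HJ, Be}.

\begin{lemma}\label{average}
Suppose that $X$ contains no isomorphic copy of $\ell_1$. Let $\{\varphi_{\xi}\}_{\xi < \lambda}$ be a sequence in $B_{X^*}$, let $A \subseteq \lambda$ be unbounded, and let $\delta > 0$. Then there are $k \geq 1$ and unbounded sets $A_1, \ldots, A_k \subseteq A$, not necessarily distinct, such that
\[
\frac{1}{k} \sum_{j = 1}^k \osc(x, A_j) \leq \delta \|x\| \qquad \text{for every } x \in X.
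\]
\end{lemma}

\begin{proof}
Assume that there is no such list of sets. We construct unit vectors $\{x_n\}_{n < \omega}$ in $X$ and unbounded sets $A_s \subseteq A$, indexed by the finite sequences $s$ of signs $\pm 1$. Begin with $A_{\emptyset} = A$. Once the $2^n$ sets $A_s$ with $s$ of length $n$ are defined, our assumption provides a unit vector $x_n$ with
\begin{equation}\label{large}
2^{-n} \sum_{s \in \{-1, 1\}^n} \osc(x_n, A_s) > \delta.
\end{equation}
For $s$ of length $n$ put
\[
c(s^{\frown} 1) = \limsup_{\xi \in A_s} \re \varphi_{\xi}(x_n), \qquad c(s^{\frown} (-1)) = \liminf_{\xi \in A_s} \re \varphi_{\xi}(x_n),
\]
and for $e \in \{-1, 1\}$ put
\[
A_{s^{\frown} e} = \{\xi \in A_s \mid |\re \varphi_{\xi}(x_n) - c(s^{\frown} e)| < 2^{-n}\}.
\]
These sets are unbounded, so the construction continues.

Let $\mu$ be the uniform product probability measure on $\Omega = \{-1, 1\}^{\omega}$. For $t \in \Omega$ define
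\[
r_n(t) = t(n), \qquad h_n(t) = c(t \upharpoonright (n + 1)).
\]
Each $h_n$ depends on finitely many coordinates, and $|h_n| \leq 1$. By \eqref{large},
\begin{equation}\label{correlation}
\int_{\Omega} h_n r_n \, d\mu = 2^{-n-1} \sum_{s \in \{-1, 1\}^n} \osc(x_n, A_s) > \frac{\delta}{2} \qquad \text{for all } n < \omega.
\end{equation}

Given $t \in \Omega$, pick $\xi_m \in A_{t \upharpoonright m}$ for each $m < \omega$, and let $\psi_t \in B_{X^*}$ be a weak$^*$ cluster point of the sequence $\{\varphi_{\xi_m}\}_{m < \omega}$. Since $\xi_m \in A_{t \upharpoonright (n + 1)}$ whenever $m > n$, we have
\begin{equation}\label{represent}
|\re \psi_t(x_n) - h_n(t)| \leq 2^{-n} \qquad \text{for all } n < \omega.
\end{equation}

By Proposition \ref{Rosenthal} there is a weakly Cauchy subsequence $\{x_{n_i}\}_{i < \omega}$. It follows from \eqref{represent} that $h_{n_i}$ converges at every point of $\Omega$ to some function $h$. By bounded convergence, $h_{n_i} \rightarrow h$ in $L_2(\mu)$. The $r_n$ are orthonormal, so $\int h r_n \, d\mu \rightarrow 0$, and therefore
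\[
\Big| \int_{\Omega} h_{n_i} r_{n_i} \, d\mu \Big| \leq \|h_{n_i} - h\|_{L_2(\mu)} + \Big| \int_{\Omega} h r_{n_i} \, d\mu \Big| \longrightarrow 0.
\]
This contradicts \eqref{correlation}.
\end{proof}

Lemma \ref{average} will give differences of averages which are eventually small at each vector. We must also keep these differences from being small in norm. For this we apply the lemma to a sequence produced by a transfinite version of Mazur's construction of basic sequences.

\begin{lemma}\label{monotone}
If $\lambda \leq \dens(X)$, then there are norm one functionals $\{\varphi_{\xi}\}_{\xi < \lambda}$ in $X^*$ such that
\[
\|g\| \leq \|g - g'\|
\]
whenever $\beta < \lambda$, $g \in \spn \{\varphi_{\xi} \mid \xi < \beta\}$ and $g' \in \spn \{\varphi_{\xi} \mid \beta \leq \xi < \lambda\}$.
\end{lemma}

\begin{proof}
For each $g \in X^*$ fix a countable set $N(g) \subseteq B_X$ with $\|g\| = \sup_{x \in N(g)} |g(x)|$. Fix also a countable dense subfield $F$ of the scalars.

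Suppose that $\varphi_{\xi}$ has been chosen for all $\xi < \beta$, and let $Q_{\beta}$ be the set of $F$-linear combinations of these functionals. The set $\bigcup_{g \in Q_{\beta}} N(g)$ has cardinality at most $|\beta| + \aleph_0 < \lambda$, so its closed linear span is a proper subspace of $X$. Let $\varphi_{\beta}$ be a norm one functional vanishing on that subspace.

Now let $g \in Q_{\beta}$, and let $g'$ be as in the statement. For each $\xi \geq \beta$ we have $g \in Q_{\xi}$, so $\varphi_{\xi}$ vanishes on $N(g)$. Hence $g'$ vanishes on $N(g)$, and
\[
\|g - g'\| \geq \sup_{x \in N(g)} |g(x)| = \|g\|.
\]
The inequality extends by continuity to all $g \in \spn \{\varphi_{\xi} \mid \xi < \beta\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approximate}]
Assume that $\lambda \leq \dens(X)$, and take $\{\varphi_{\xi}\}_{\xi < \lambda}$ from Lemma \ref{monotone}.

Suppose first that $\limsup_{\xi < \lambda} \re \varphi_{\xi}(x) \leq 0$ for every $x \in X$. Applying this to $\pm x$, and in the complex case also to $\pm ix$, we get $\limsup_{\xi < \lambda} |\varphi_{\xi}(x)| = 0$. So we may take $f_{\alpha} = \varphi_{\alpha}$.

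Otherwise there are a unit vector $y \in X$ and a number $c > 0$ for which
\[
A = \{\xi < \lambda \mid \re \varphi_{\xi}(y) > c\}
\]
is unbounded. Apply Lemma \ref{average} to $A$ with $\delta = c \varepsilon / 2$, obtaining $A_1, \ldots, A_k \subseteq A$. For each $\alpha < \lambda$ choose ordinals $\xi_j(\alpha) \in A_j$ with $\xi_j(\alpha) \geq \alpha$, for $1 \leq j \leq k$. Then choose ordinals $\eta_j(\alpha) \in A_j$, for $1 \leq j \leq k$, each larger than all of $\xi_1(\alpha), \ldots, \xi_k(\alpha)$. Put
\[
g_{\alpha} = \frac{1}{k} \sum_{j = 1}^k \varphi_{\xi_j(\alpha)}, \qquad g'_{\alpha} = \frac{1}{k} \sum_{j = 1}^k \varphi_{\eta_j(\alpha)}, \qquad d_{\alpha} = g_{\alpha} - g'_{\alpha}.
\]
Lemma \ref{monotone} and the definition of $A$ give a lower bound which does not depend on $k$:
\begin{equation}\label{lower}
\|d_{\alpha}\| \geq \|g_{\alpha}\| \geq \re g_{\alpha}(y) > c.
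\end{equation}
On the other hand, $\xi_j(\alpha)$ and $\eta_j(\alpha)$ both lie in $A_j$ and are at least $\alpha$. So for every $x \in X$,
\[
\limsup_{\alpha < \lambda} |\re d_{\alpha}(x)| \leq \frac{1}{k} \sum_{j = 1}^k \osc(x, A_j) \leq \delta \|x\|.
\]
In the complex case, the same estimate at $ix$ bounds the imaginary part. For either field we obtain
\begin{equation}\label{upper}
\limsup_{\alpha < \lambda} |d_{\alpha}(x)| \leq 2 \delta \|x\| = c \varepsilon \|x\|.
\end{equation}
By \eqref{lower} and \eqref{upper}, the functionals $f_{\alpha} = d_{\alpha} / \|d_{\alpha}\|$ are as required.

For the converse, suppose that $\{f_{\alpha}\}_{\alpha < \lambda}$ is as in the theorem and that $X$ has a dense subset $D$ with $|D| < \lambda$. Fix $\varepsilon < \varepsilon' < 1$. For each $x \in D$ we have $|f_{\alpha}(x)| \leq \varepsilon' \|x\|$ for all sufficiently large $\alpha$. Since $\lambda$ is regular, a single $\alpha$ works for all $x \in D$. Then $\|f_{\alpha}\| \leq \varepsilon' < 1$, which is impossible.
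\end{proof}

\section{Proof of Theorem \ref{lengths}}\label{seclengths}

We need two known sufficient conditions for the existence of a separable quotient, and we include their proofs. The first allows us to apply Theorem \ref{approximate}.

\begin{lemma}\label{ellone}
If a Banach space $X$ contains an isomorphic copy of $\ell_1$, then $\ell_2$ is isomorphic to a quotient of $X$.
\end{lemma}

\begin{proof}
Let $Y \subseteq X$ be isomorphic to $\ell_1$. Every separable Banach space is a quotient of $\ell_1$, so there is a bounded linear surjection $q : Y \rightarrow \ell_2$. By Grothendieck's theorem, every bounded operator from $\ell_1$ to $\ell_2$ is absolutely summing, and hence $2$-summing \cite[Theorems 1.13 and 2.8]{DJT}. A $2$-summing operator defined on a subspace of a Banach space extends to a bounded operator on the whole space, with the same target \cite[Theorem 4.15]{DJT}. Such an extension of $q$ maps $X$ onto $\ell_2$.
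\end{proof}

The second is \'Sliwa's criterion in terms of strongly normal sequences \cite{Sl}. It is closely related to the criterion of Saxon and Wilansky in terms of dense subspaces which are not barrelled \cite{SW}.

\begin{lemma}\label{summable}
Let $X$ be a Banach space, and let $\{u_n\}_{n < \omega}$ be norm one functionals on $X$ such that
\[
D = \Big\{ x \in X \;\Big|\; \sum_{n < \omega} |u_n(x)| < \infty \Big\}
\]
is dense in $X$. Then $X$ has a separable quotient.
\end{lemma}

\begin{proof}
The sequence $\{u_n\}_{n < \omega}$ is bounded and tends to zero pointwise on $D$, so it is weak$^*$ null.

We claim that if $E \subseteq X^*$ is a finite-dimensional subspace, then $\dist(u_n, E) > 1/3$ for all large $n$. If not, then along a subsequence there are $e_n \in E$ with $\|e_n - u_n\| \leq 1/3$, and we may assume that $e_n \rightarrow e$ in norm. Since $\|u_n\| = 1$, we have $\|e\| \geq 2/3$. But $e$ is also the weak$^*$ limit of $e_n - u_n$, so $\|e\| \leq 1/3$. This proves the claim.

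We now choose terms $v_k = u_{n_k}$, with $n_1 < n_2 < \cdots$, and vectors $x_k \in X$ such that for all $k \geq 1$

\begin{enumerate}[(i)]

\item $\|x_k\| \leq 3$ and $v_k(x_k) = 1$;

\item $v_j(x_k) = 0$ for $1 \leq j < k$; and

\item $|v_k(x_j)| \leq 2^{-k}$ for $1 \leq j < k$.

\end{enumerate}

\noindent At stage $k$, condition (iii) holds for all sufficiently large choices of $n_k$, because the sequence is weak$^*$ null. By the Hahn--Banach theorem, the restriction of $u_n$ to $\bigcap_{j < k} \ker v_j$ has norm $\dist(u_n, \spn \{v_j \mid j < k\})$. By the claim this exceeds $1/3$ for large $n$. So for $n_k$ large there is an $x_k$ satisfying (i) and (ii).

Define $S : \ell_1 \rightarrow X$ by $Sa = \sum_{j \geq 1} a_j x_j$, and for $a \in \ell_1$ let $Ta$ be the sequence $\{v_k(Sa)\}_{k \geq 1}$. By (i) and (ii),
\[
(Ta)_k = a_k + \sum_{j < k} a_j v_k(x_j).
\]
By (iii),
\[
\|Ta - a\|_1 \leq \sum_{j \geq 1} |a_j| \sum_{k > j} 2^{-k} \leq \tfrac{1}{2} \|a\|_1.
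\]
Thus $T$ is an invertible operator on $\ell_1$.

Let $N = \bigcap_{k \geq 1} \ker v_k$, and let $q : X \rightarrow X/N$ be the quotient map. If $x \in D$, then $b = \{v_k(x)\}_{k \geq 1}$ belongs to $\ell_1$, and $x - ST^{-1}b \in N$. Hence the dense set $q(D)$ is contained in the separable subspace $q(S(\ell_1))$, so $X/N$ is separable. The $v_k$ vanish on $N$ and are linearly independent by (i) and (ii), so $X/N$ is infinite-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lengths}]
We begin with (3) $\Rightarrow$ (2). By Lemma \ref{ellone}, the space $X$ contains no copy of $\ell_1$. So for each $n < \omega$, Theorem \ref{approximate} provides norm one functionals $\{f_{n, \beta}\}_{\beta < \lambda}$ with
\[
\limsup_{\beta < \lambda} |f_{n, \beta}(x)| \leq 2^{-n-1} \|x\| \qquad \text{for every } x \in X.
\]
For $\alpha < \lambda$ define
\[
Z_{\alpha} = \Big\{ x \in X \;\Big|\; \sup_{n < \omega} \ \sup_{\alpha \leq \beta < \lambda} 2^n |f_{n, \beta}(x)| < \infty \Big\}.
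\]
Each $Z_{\alpha}$ is a linear subspace, not necessarily closed, and $Z_{\alpha} \subseteq Z_{\alpha'}$ for $\alpha \leq \alpha'$.

These subspaces cover $X$. Indeed, given $x \in X$, for each $n$ there is $\alpha_n < \lambda$ such that $|f_{n, \beta}(x)| \leq 2^{-n} \|x\|$ for all $\beta \geq \alpha_n$. As $\lambda$ is regular and uncountable, the ordinal $\alpha = \sup_n \alpha_n$ is less than $\lambda$, and $x \in Z_{\alpha}$.

None of these subspaces is dense. Indeed, the norm one functionals $u_n = f_{n, \alpha}$ satisfy $\sum_n |u_n(x)| < \infty$ for every $x \in Z_{\alpha}$. If $Z_{\alpha}$ were dense, Lemma \ref{summable} would give a separable quotient of $X$.

We may therefore choose, for each $\alpha < \lambda$, a norm one functional $f_{\alpha}$ vanishing on $Z_{\alpha}$. Each $x \in X$ lies in some $Z_{\alpha}$, and then $f_{\beta}(x) = 0$ for all $\beta \geq \alpha$. This proves (2).

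For (2) $\Rightarrow$ (1), put $Y_{\alpha} = \bigcap_{\alpha \leq \beta < \lambda} \ker f_{\beta}$. This is a nondecreasing sequence of proper closed subspaces with union $X$. In particular, for each $\alpha < \lambda$ there is $\alpha' > \alpha$ with $Y_{\alpha'} \neq Y_{\alpha}$. Since $\lambda$ is regular, we can recursively select a strictly increasing subsequence of length $\lambda$. Its indices are cofinal in $\lambda$, so its union is still $X$.

For (1) $\Rightarrow$ (3), let $\{X_{\alpha}\}_{\alpha < \lambda}$ be an exhausting chain. Choose $x_{\alpha} \in X_{\alpha + 1}$ with $\dist(x_{\alpha}, X_{\alpha}) \geq 1$. These vectors are at mutual distance at least $1$, so $\lambda \leq \dens(X)$. If $\lambda = \omega$, then norm one functionals $u_n$ vanishing on $X_n$ would satisfy the hypothesis of Lemma \ref{summable}, and $X$ would have a separable quotient. Hence $\lambda \geq \omega_1$.
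\end{proof}

\section{Theorems \ref{main} and \ref{consequences}}\label{secmain}

The remaining theorems follow quickly from Theorem \ref{lengths}. Note that an exhausting chain of regular uncountable length has union equal to $X$. This is because every sequence in the union lies in a single member of the chain, so the union is closed.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that there is a quotient map $q$ from $X$ onto an infinite-dimensional separable space $Y$. Take a strictly increasing sequence $\{E_n\}_{n < \omega}$ of finite-dimensional subspaces of $Y$ with dense union. The closed subspaces $q^{-1}(E_n)$ are strictly increasing, and their union is dense because $q$ is open. So $\cof(X) = \omega$.

Suppose instead that $X$ has no separable quotient. Then $X$ is not itself separable, so $\omega_1 \leq \dens(X)$. By Theorem \ref{lengths} there is an exhausting chain of length $\omega_1$, and its union is $X$.
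\end{proof}

\begin{proof}[Proof of Theorem \ref{consequences}]
We assume that $X$ has no separable quotient and show that each of (1), (2) and (3) fails. Let $\{f_{\alpha}\}_{\alpha < \omega_1}$ be as in Theorem \ref{lengths} (2).

The closed hyperplanes $\ker f_{\alpha}$ cover $X$, so (1) fails.

A nonzero functional occurs only countably often among the $f_{\alpha}$, since it is nonzero at some vector. So $P = \{(f_{\alpha}, 0) \mid \alpha < \omega_1\}$ is an uncountable subset of $B_{X^*} \times B_{X^*}$ disjoint from the diagonal. Every weak$^*$ neighborhood of $(0, 0)$ contains all but countably many points of $P$. Hence $(0, 0)$ lies in the closure of every uncountable subset of $P$, and (2) fails.

Finally, suppose that $\kappa = \dens(X) \geq \omega_2$, and let $Y \subseteq X$ have cardinality $\kappa$. Put $\lambda = \omega_1$ if $\cf(\kappa) \neq \omega_1$, and $\lambda = \omega_2$ otherwise. In both cases $\lambda < \kappa$ and $\lambda \neq \cf(\kappa)$. By Theorem \ref{lengths}, $X$ is the union of an increasing sequence $\{X_{\alpha}\}_{\alpha < \lambda}$ of proper closed subspaces. The cardinals $|Y \cap X_{\alpha}|$ are nondecreasing, and their supremum is $\kappa$ because $\lambda < \kappa$. If they were all less than $\kappa$, we would have $\cf(\kappa) = \lambda$. So some $Y \cap X_{\alpha}$ has cardinality $\kappa$, and its linear span is not dense. Thus $Y$ is not overcomplete, and (3) fails.
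\end{proof}

\begin{thebibliography}{99}

\bibitem{Arg} S. A. Argyros, \emph{A description of the space with no separable quotient presented by OpenAI}, arXiv:2611.21328 (2026).

\bibitem{ADK} S. A. Argyros, P. Dodos, V. Kanellopoulos, \emph{Unconditional families in Banach spaces}, Math. Ann. 341 (2008), 15--38.

\bibitem{Be} E. Behrends, \emph{New proofs of Rosenthal's $\ell^1$-theorem and the Josefson--Nissenzweig theorem}, arXiv:math/9403211 (1994).

\bibitem{DJT} J. Diestel, H. Jarchow, A. Tonge, \emph{Absolutely Summing Operators}, Cambridge Studies in Advanced Mathematics 43, Cambridge University Press, 1995.

\bibitem{Dor} L. E. Dor, \emph{On sequences spanning a complex $l^1$ space}, Proc. Amer. Math. Soc. 47 (1975), 515--516.

\bibitem{DP} A. Dow, O. Pavlov, \emph{More about spaces with a small diagonal}, Fund. Math. 191 (2006), 67--80.

\bibitem{Ge} S. Geschke, \emph{The coinitiality of a compact space}, Topology Proc. 30 (2006), 237--250.

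\bibitem{GGMS} N. Ghoussoub, G. Godefroy, B. Maurey, W. Schachermayer, \emph{Some topological and geometrical structures in Banach spaces}, Mem. Amer. Math. Soc. 70 (1987), no. 378.

\bibitem{GK} D. G{\l}odkowski, P. Koszmider, \emph{On coverings of Banach spaces and their subsets by hyperplanes}, Proc. Amer. Math. Soc. 150 (2022), 817--831; arXiv:2103.05097.

\bibitem{HJ} J. Hagler, W. B. Johnson, \emph{On Banach spaces whose dual balls are not weak$^*$ sequentially compact}, Israel J. Math. 28 (1977), 325--330.

\bibitem{Jo} B. Josefson, \emph{Weak sequential convergence in the dual of a Banach space does not imply norm convergence}, Ark. Mat. 13 (1975), 79--89.

\bibitem{Kop} S. Koppelberg, \emph{Boolean algebras as unions of chains of subalgebras}, Algebra Universalis 7 (1977), 195--203.

\bibitem{Ni} A. Nissenzweig, \emph{$w^*$ sequential convergence}, Israel J. Math. 22 (1975), 266--272.

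\bibitem{OAI} OpenAI, \emph{Relative independence of the separable quotient problem}, preprint, 23 September 2026, \texttt{github.com/openai/math}.

\bibitem{Ro} H. P. Rosenthal, \emph{A characterization of Banach spaces containing $l^1$}, Proc. Nat. Acad. Sci. U.S.A. 71 (1974), 2411--2413.

\bibitem{RS} T. Russo, J. Somaglia, \emph{Overcomplete sets in non-separable Banach spaces}, Proc. Amer. Math. Soc. 149 (2021), 701--714.

\bibitem{SW} S. A. Saxon, A. Wilansky, \emph{The equivalence of some Banach space problems}, Colloq. Math. 37 (1977), 217--226.

\bibitem{Sl} W. \'Sliwa, \emph{The separable quotient problem and the strongly normal sequences}, J. Math. Soc. Japan 64 (2012), 387--397.

\end{thebibliography}

\end{document}
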